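# The moving contact line problem with an arbitrary contact angle: well-posedness and the energy criterion for stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the incompressible Navier–Stokes equations with surface tension, Navier slip and a moving contact line at a prescribed angle $\theta\in(0,\pi)$. We prove local well-posedness for large data, for one or two fluids, in any smooth container in dimension two or three. We also prove that the capillary energy decides the nonlinear stability of equilibria. In particular, an isolated smooth equilibrium, even a degenerate one, is stable if and only if it locally minimizes the energy at fixed volume. This gives the Rayleigh–Taylor threshold for every contact angle, and settles the critical case for a right angle.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded smooth domain, divided by an interface $\Gamma(t)$ into two regions $\Omega_\pm(t)$. The density $\rho$, viscosity $\mu$ and wall friction $\beta$ take constant values $\rho_\pm>0$, $\mu_\pm>0$, $\beta_\pm\ge0$. Let $\sigma>0$, $\theta\in(0,\pi)$, and let $G$ be a smooth potential. With $Du=\operatorname{sym}\nabla u$ and $\mathbb S=2\mu Du-PI$, the equations are
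$$
\begin{aligned}
&\rho(\partial_tu+u\cdot\nabla u)=\operatorname{div}\mathbb S-\rho\nabla G,\quad \operatorname{div}u=0&&\text{in }\Omega_\pm(t),\\
&[\![u]\!]=0,\quad [\![\mathbb S]\!]n=\sigma(\operatorname{div}_\Gamma n)n,\quad V_\Gamma=u\cdot n&&\text{on }\Gamma(t),\\
&u\cdot n_{\partial\Omega}=0,\quad(\mathbb Sn_{\partial\Omega}+\beta u)_{\tan}=0&&\text{on }\partial\Omega,\\
&\Gamma(t)\text{ meets }\partial\Omega\text{ at the angle }\theta&&\text{(Young's law)}.
\end{aligned}\tag{1.1}
$$
Here $n$ points into $\Omega_+$, $[\![f]\!]=f_+-f_-$, $V_\Gamma$ is the normal velocity, and the angle is measured in $\Omega_-$. In the *one-fluid problem*, $\rho_+=\mu_+=\beta_+=0$ and $u$ is defined only in $\Omega_-(t)$. The potential energy is
$$E(\Gamma)=\sigma|\Gamma|-\sigma\cos\theta\,|\partial\Omega_-\cap\partial\Omega|+\int_\Omega\rho G .$$

### 1.2 Previous results

System (1.1) is the classical slip model of wetting [5], which removes the no-slip paradox of Huh and Scriven [13]. Its solutions are in general still singular at the contact line [6]. The following results are known.

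* **Right angle.** Well-posedness results are due to Schweizer [17], Bodea [4], Wilke [20] and Watanabe [19]. Wilke treats two fluids in a cylinder, with $\beta=0$ and small data, by reflection across the wall. He finds a critical surface tension $\sigma_c$ such that the flat interface is stable for $\sigma>\sigma_c$ and unstable for $\sigma<\sigma_c$.
* **Other prescribed angles.** Gnann, Knüpfer, Lam, Masmoudi and Sauer [7] prove local well-posedness for one Stokes fluid in a two-dimensional wedge, for small angles and small data satisfying two compatibility conditions. They also determine the logarithmic singularity of the pressure.
* **A dynamic angle.** With the relaxation law of Ren and E [16] in place of Young's law, there is a two-dimensional theory for one fluid near equilibrium [10, 11, 21]. In three dimensions, Guo, Tice and Yang [12] prove a priori decay estimates near equilibrium and leave the construction of solutions open.

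To my knowledge, Theorem 1 below is the first existence theorem for this evolution problem with $\theta\ne\pi/2$ that covers any one of three dimensions, two fluids, or large data. We do not treat the relaxation law or derive corner expansions.

### 1.3 The phase space

Fix a smooth compact connected hypersurface $\Sigma$ that meets $\partial\Omega$ transversally along $\partial\Sigma\neq\emptyset$ and divides $\Omega$ into domains $\Omega_\pm$. Follow a vector field tangent to $\partial\Omega$ and transversal to $\Sigma$, and reparametrize its flow lines. This gives collar coordinates $(p,z)\in\Sigma\times(-z_0,z_0)$ in which $\Omega_+$ is $\{z>0\}$, the wall is $\{p\in\partial\Sigma\}$, and $dx=dS\,dz$. For $v=(v',v^z)$ we have $\operatorname{div}v=\operatorname{div}_\Sigma v'+\partial_zv^z$. Put $Bv=v^z|_\Sigma$.

Extend a function $h$ on $\Sigma$ as follows. In a chart onto $\mathbb R^{d-1}$ or $\{p_1\ge0\}$ set
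$$\bar h(p,z)=\int\phi(q)\,h(p+|z|q)\,dq,\qquad \phi\in C_c^\infty(\{q_1>0\}),\quad \int\phi=1,\quad\int q\phi=0. \tag{1.2}$$
Patch with a partition of unity and multiply by a cutoff in $z$ equal to one near $0$. Define
$$\Phi(p,z)=(p,z+\bar h),\qquad J=\det\nabla\Phi=1+\partial_z\bar h,\qquad \Pi=J^{-1}\nabla\Phi,$$
with $\Phi$ the identity outside the collar. If $J>0$, then $\Phi$ is a diffeomorphism taking $\Sigma$ to $\Gamma_h=\{z=h(p)\}$. As in [3], write $u\circ\Phi=\Pi v$. Then $u$ is solenoidal and tangent to the wall exactly when $v$ is, and $V_\Gamma=u\cdot n$ becomes $\partial_th=Bv$.

Let $Z_1,\dots,Z_m$ generate the module of smooth vector fields tangent to both $\partial\Omega$ and $\Sigma$. Put $H^s_Z=\{f\in H^s:Z_if\in H^s\text{ for all }i\}$, with norm $\|\cdot\|_{s,Z}$. Let $V^s$ be the $H^s$-closure of the smooth solenoidal fields tangent to the wall, restricted to $\Omega_-$ in the one-fluid problem, and let $V^s_Z=V^s\cap H^s_Z$. For $0<\delta<\frac14$ define
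$$\mathcal M^\delta=\{(v,h)\in V_Z^{1+\delta}\times H_Z^{3/2+\delta}(\Sigma):\ \min J>0,\ \Gamma_h\text{ satisfies Young's law}\}.$$
By Lemma 5 below, $u$ is then continuous and $\Gamma_h$ is $C^1$ up to the contact line.

A *solution* is a curve $(v,h)$ that, on each compact time interval, is continuous in some $\mathcal M^\delta$ and satisfies $\partial_th=Bv$ and the variational form of (1.1):
$$\int\Big\{\int_\Omega\big(\rho u\cdot(\partial_t\psi+u\cdot\nabla\psi)-2\mu Du:D\psi\big)-\int_{\partial\Omega}\beta u\cdot\psi-dE(\Gamma_h;\psi)\Big\}dt=0. \tag{1.3}$$
Here $\psi$ ranges over smooth solenoidal fields, tangent to the wall and compactly supported in time, and $dE(\Gamma;\psi)$ is the first variation of $E$ along $\psi$. The kinematic condition and Young's law hold pointwise.

### 1.4 Results

All statements hold for one and for two fluids, and for every $\theta\in(0,\pi)$.

**Theorem 1.** *Let $(v_0,h_0)\in\mathcal M^{\delta_0}$. There is $\delta_1\in(0,\delta_0]$ with the following property. For each $\delta\in(0,\delta_1]$ there is $\tau>0$ such that all data near $(v_0,h_0)$ in $\mathcal M^\delta$ have solutions in $C([0,\tau];\mathcal M^\delta)$, depending Lipschitz continuously on the data.*

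*Solutions are unique, conserve $\int h$, and satisfy*
$$\frac d{dt}\Big(\frac12\int\rho|u|^2+E\Big)=-\int2\mu|Du|^2-\int_{\partial\Omega}\beta|u|^2. \tag{1.4}$$
*If the maximal existence time $T_*$ is finite, then $\|v\|_{1+\delta,Z}+\|h\|_{3/2+\delta,Z}+\|1/J\|_\infty\to\infty$ as $t\to T_*$, for every $\delta$.*

Taking $h_0=0$, the theorem covers every smooth connected interface meeting the wall at the angle $\theta$, with every smooth solenoidal velocity tangent to the wall. No smallness or stress compatibility condition is needed. The contact line moves wherever $Bv\ne0$ on $\partial\Sigma$, also when $\beta>0$.

Write $E(h)=E(\Gamma_h)$ and $\mathcal M_0^\delta=\mathcal M^\delta\cap\{\int h=0\}$. An *equilibrium* is a state with $v=0$ and $h$ critical for $E$ at fixed volume. *Stable* means Lyapunov stable in $\mathcal M_0^\delta$, including global existence for nearby data. *Local minimizers* are taken among $C^1$-small $h$ with $\int h=0$.

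**Theorem 2.** *Let $\Sigma$ be an equilibrium, let $\beta>0$ for each fluid present, and let $\delta>0$ be small.*

(a) *If $E''(0)[h,h]>0$ for all nonzero $h\in H^1(\Sigma)$ of mean zero, then $\Sigma$ is exponentially stable in $\mathcal M_0^\delta$.*

(b) *If $E''(0)[h,h]<0$ for one such $h$, then $\Sigma$ is unstable. Indeed, a nonconstant solution converges to it as $t\to-\infty$.*

(c) *If $\Sigma$ is a strict local minimizer, it is stable.*

(d) *If $\Sigma$ is not a local minimizer, and no nearby equilibrium in $\mathcal M_0^\delta$ has smaller energy, it is unstable.*

*In particular, if $\Sigma$ is an isolated equilibrium in $\mathcal M_0^\delta$, it is stable if and only if it is a local minimizer.*

**Corollary 3 (Rayleigh–Taylor threshold).** *In Theorem 2 let $G=gx_d$. Suppose that $\Sigma$ is a smooth graph $x_d=f_0(x')$ in a cylindrical part of $\Omega$ with cross-section $D$, and that $\Omega_+$ lies on top. Put $W=(1+|\nabla f_0|^2)^{1/2}$ and*
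$$\kappa_*=\min\Big\{\int_D\frac{|\nabla f|^2}{W}-\frac{(\nabla f_0\cdot\nabla f)^2}{W^3}\ :\ \int_Df=0,\ \int_Df^2=1\Big\}.$$
*Then $\Sigma$ is exponentially stable if $[\![\rho]\!]g<\sigma\kappa_*$, and unstable if $[\![\rho]\!]g>\sigma\kappa_*$. If $\theta=\pi/2$ and $f_0=0$, it is also unstable when $[\![\rho]\!]g=\sigma\kappa_*$.*

We turn (1.1) into a smooth parabolic equation on an open subset of a Hilbert space. Taking the first variation of $E$ as an unknown makes Young's law linear (Section 3). A resolvent estimate at the borderline regularity $H^1\times H^{3/2}$ needs no information about corner exponents, and extrapolates slightly above that regularity (Section 4). A triangular factorization then removes the dependence of the inertia on $h$ (Section 5). Derivatives along the contact line are also used in [12].

Sections 2–6 treat two fluids. Section 7 gives the changes for one fluid.

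## 2. Conormal calculus

Write $H^{-s}=(H^s)^*$ and $V^{-s}=(V^s)^*$ for $s>0$. The spaces $V^s$, $0\le s<\frac32$, form a complex interpolation scale, because the Leray projection is bounded on $H^s(\Omega)$.

The flow of each $Z_i$ defines a strongly continuous group $U_t$. It acts by pull-back on $H^s$, by Piola pull-back on $V^s$ for $s\ge 0$, and by inverse transposition on $(V^s)^*$. For any such space $Y$, let $Y_Z$ be the common domain of the generators, which we also denote by $Z_i$. This agrees with the earlier notation. Compact inclusions $Y\subset Y'$ give compact inclusions $Y_Z\subset Y'_Z$. By Friedrichs' lemma, smooth functions are dense in $H^s_Z$ for $s\ge0$.

Call $T\in\mathcal L(Y,Y')$ *regular* if $\|U_tT-TU_t\|=O(t)$ for each flow, that is, if all $[Z_i,T]$ are bounded. Regular operators map $Y_Z$ to $Y_Z'$, and are closed under products, transposes and inverses. Call $T$ *admissible* if it is a limit of regular operators in $\mathcal L(Y,Y')\cap\mathcal L(Y_Z,Y'_Z)$.

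Traces, derivatives and multiplication by smooth functions are regular. So is multiplication by $\rho$, $\mu$ or $\beta$ on $H^r$ for $|r|<\frac12$.

The extension $h\mapsto\bar h$ is regular from $H^r(\Sigma)$ to $H^{r+1/2}(\Omega)$ for $r\in(0,1)\cup(1,2)$. On each side of $\Sigma$, boundedness is the usual trace extension estimate. In a commutator with $Z_i$, the factor $(\nabla h)(p+|z|q)$ is multiplied by $|z|$ times a function smooth on that side. Integration by parts in $q$ therefore gives an operator of type (1.2), with a kernel depending smoothly on $(p,z)$. For smooth $h$, both $\bar h$ and these commutators are $C^1$ across $\Sigma$, since $\int q\phi=0$. Thus the one-sided estimates combine.

**Lemma 4.** *Let $T:Y\to Y'$ be invertible with $\|T^{-1}\|\le C_0$. Suppose $T=T_1+T_2$, where $T_1$ is regular with $\|[Z_i,T_1]\|\le C_1$, and $T_2$ has norm at most $\varepsilon(C_0)$ in $\mathcal L(Y,Y')\cap\mathcal L(Y_Z,Y_Z')$. Then $T:Y_Z\to Y'_Z$ is invertible, with a bound depending only on $C_0,C_1$. In particular, the inverse of an invertible admissible operator is admissible.*

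*Proof.* We have $\|T_1^{-1}\|\le2C_0$ and $[Z_i,T_1^{-1}]=-T_1^{-1}[Z_i,T_1]T_1^{-1}$. Use the norms $(\|f\|^2+\kappa^2\sum\|Z_if\|^2)^{1/2}$ with $\kappa=\kappa(C_0,C_1)$ small. In these norms $\|T_1^{-1}\|\le3C_0$ and $\|T_2\|\le2\varepsilon$. A Neumann series concludes. ∎

**Lemma 5.** *Let $(M,s)$ be $(\Omega,1+\delta)$ or $(\Sigma,\frac12+\delta)$, let $\mathcal A=H^s_Z(M)$, and let $|r|\le s$.*

(i) *We have $\|af\|_r\lesssim\|a\|_s^{1/2}\|a\|_{s,Z}^{1/2}\|f\|_r$ and $\|af\|_r\lesssim\|a\|_s\|f\|_{r,Z}$. The space $\mathcal A$ is a Banach algebra of continuous functions, and multiplication by $a\in\mathcal A$ is admissible on $H^r$.*

(ii) *For smooth $F$, the map $a\mapsto F(x,a)$ is smooth on real vector-valued $a\in\mathcal A$.*

(iii) *If $|r|<s$ and $f\in H^r_Z$, then $a\mapsto af$ is compact from $\mathcal A$ to $H_Z^r$.*

(iv) *If $a\in\mathcal A$, $r\ge0$ and $f_k\rightharpoonup0$ in $H^r$, then $\limsup\|af_k\|_r\le C\|a\|_\infty\limsup\|f_k\|_r$.*

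*Proof.* (i) For $d=2$ we have $2s>\dim M$, and the estimates are classical. For $d=3$ the $Z_i$ have no common zero. Localize to a chart where one of them is $\partial_1$. Extend across the boundary by reflection, or by zero for negative orders. If $\xi+\eta+\zeta=0$, then
$$\langle\xi\rangle^{-s}\langle\eta\rangle^{-r}\langle\zeta\rangle^{r}\lesssim\langle\xi\rangle^{-s}+\langle\eta\rangle^{-s}+\langle\zeta\rangle^{-s}.$$
Since $2s>\dim M-1$, each weight on the right is square integrable in the frequency variables other than the first. Cauchy–Schwarz in those variables gives
$$\Big|\int afg\Big|\lesssim\iint a^\sharp(\xi_1)f^\sharp(\eta_1)g^\sharp(-\xi_1-\eta_1)\,d\xi_1d\eta_1,$$
where $a^\sharp,f^\sharp,g^\sharp$ are the corresponding partial $L^2$ norms of $\langle\xi\rangle^s\hat a$, $\langle\eta\rangle^r\hat f$, $\langle\zeta\rangle^{-r}\hat g$. Apply Young's inequality with $a^\sharp$ or $f^\sharp$ in $L^1$, using $\|k\|_{L^1}^2\lesssim\|k\|_{L^2}\|\langle\cdot\rangle k\|_{L^2}$. This gives both estimates, and also $\hat a\in L^1$. The rest follows from Leibniz' rule and density.

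(ii) Moser's inequality bounds $\|e^{it\cdot a}\|_s$ polynomially in $t$. The identity $Z_je^{it\cdot a}=i(t\cdot Z_ja)e^{it\cdot a}$ and the first estimate in (i) give the same for $\|e^{it\cdot a}\|_{s,Z}$. Now cut off $F$ and use Fourier inversion, counting $x$ among the components of $a$.

(iii) Apply (i) with a slightly smaller $s$.

(iv) For smooth $a$ this holds because $[\langle D\rangle^r,a]$ has order $r-1$. The general case follows by density. ∎

Put $jh=(h,\nabla h)$. We regard $H^{-1/2+\delta}(\Sigma)\oplus H^\delta(\partial\Sigma)$ as a subspace of $H^{-1}(\Sigma)$, the second summand acting on boundary values.

**Lemma 6.** *Let $\mathfrak a\in H_Z^{1/2+\delta}(\Sigma)$ be symmetric and positive definite, and let $\langle Kh,\chi\rangle=\int\mathfrak a\,jh\cdot j\chi$. Then $K$ is an admissible isomorphism*
$$H^{1+r}\to H^{-1+r}\quad(|r|<\tfrac12),\qquad H^{3/2+\delta}\to H^{-1/2+\delta}(\Sigma)\oplus H^\delta(\partial\Sigma).$$

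*Proof.* Admissibility follows from Lemma 5 and Green's formula. For smooth $\mathfrak a$, invertibility is the classical theory of the conormal problem [14].

In general, consider the second map, or the first with $r\ge0$. Suppose $h_k\rightharpoonup0$ and $Kh_k\to0$. Given $p\in\Sigma$, choose an operator $K_p$ with smooth positive coefficients equal to $\mathfrak a(p)$ at $p$. For a cutoff $\chi$ near $p$, the commutator $[K,\chi]$ is compact, so $K(\chi h_k)\to0$. By Lemma 5(iv) and the continuity of $\mathfrak a$,
$$\limsup\|\chi h_k\|\le C_p\limsup\|(K_p-K)(\chi h_k)\|\le\tfrac12\limsup\|\chi h_k\|$$
if $\chi$ has small support. A finite cover gives $h_k\to0$. Hence $K$ is semi-Fredholm. Deforming $\mathfrak a$ linearly to the identity shows that its index is zero, and coercivity gives injectivity. Duality covers $r<0$. ∎

**Lemma 7.** *There is an operator $R$, bounded $H^{-1/2}(\Sigma)\to V^0$ and $H^{1/2}(\Sigma)\to V^1$, with $BR\chi=\chi-\chi_\Sigma$, where $\chi_\Sigma$ is the mean of $\chi$.*

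*Proof.* Let $e_k$ be the orthonormal Neumann eigenfunctions of $\Sigma$ with eigenvalues $\kappa_k>0$. Take $\zeta\in C_c^\infty(\mathbb R)$ with small support and $\zeta(0)=1$, and put $\zeta_k(z)=\zeta(\sqrt{\kappa_k}z)$. Define $R1=0$ and
$$Re_k=(\kappa_k^{-1}\zeta_k'\nabla e_k,\ \zeta_ke_k).$$
These fields are solenoidal and tangent to the wall. Orthogonality and Neumann $H^2$ regularity give $\|R\sum c_ke_k\|_l^2\lesssim\sum\kappa_k^{l-1/2}|c_k|^2$ for $l=0,1$. ∎

## 3. The transformed equations

Writing the wall energy as the integral of a divergence, we have $E(h)=\int_\Sigma\ell(p,jh)$, where $\ell$ is smooth and has positive definite Hessian in $\nabla h$. By Lemma 5, $E'$ is a smooth map from an open subset of $H_Z^{3/2+\delta}$ to $H_Z^{-1/2+\delta}(\Sigma)\oplus H_Z^\delta(\partial\Sigma)$. Its boundary component is a positive multiple of $\cos\theta_h-\cos\theta$, where $\theta_h$ is the contact angle of $\Gamma_h$. Thus
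$$\text{Young's law holds}\iff E'(h)\in H^{-1/2+\delta}(\Sigma). \tag{3.1}$$

Let $D_hU=\operatorname{sym}(\nabla U(\nabla\Phi)^{-1})$ and $c=v-\overline{Bv}\,\partial_z$, the bar denoting the extension (1.2). Let $J_\partial$ be the Jacobian of $\Phi$ on the wall, and let a dot denote the derivative with respect to $h$ in the direction $Bv$. Define
$$
\begin{aligned}
\langle M(h)v,\varphi\rangle&=\int\rho J\,\Pi v\cdot\Pi\varphi,\qquad
\langle A(h)v,\varphi\rangle=\int2\mu J\,D_h(\Pi v):D_h(\Pi\varphi),\\
\langle\mathcal R(v,h),\varphi\rangle&=\int_{\partial\Omega}\beta J_\partial\,\Pi v\cdot\Pi\varphi-\int\rho\,\Pi v\cdot\big(J\dot\Pi\varphi+(c\cdot\nabla)(\Pi\varphi)\big).
\end{aligned}
$$
Put $\mathcal F(v,h)=A(h)v+B^*E'(h)+\mathcal R(v,h)$. Off $\mathcal M^\delta$ we use only the interior component of $E'(h)$ here.

**Lemma 8.** *The maps $\mathcal F$ and $\mathcal R$ are smooth, with values in $V_Z^{-1+\delta}$ and $V_Z^{-3/4}$ respectively. A continuous curve in $\mathcal M^\delta$ is a solution if and only if*
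$$\partial_t(M(h)v)+\mathcal F(v,h)=0,\qquad\partial_th=Bv. \tag{3.2}$$
*Every solution conserves $\int h$ and satisfies (1.4).*

*Proof.* The functions $v,c,J,\Pi,(\nabla\Phi)^{-1}$ belong to the algebra $H_Z^{1+\delta}(\Omega)$, and $\nabla\Pi,\dot\Pi\in H_Z^\delta$. To form $A(h)v$, one takes an element of $H_Z^\delta$, applies $\nabla^*:H^\delta\to H^{-1+\delta}$, multiplies by $\Pi^T$, and restricts to solenoidal fields. The functional $\mathcal R$ has the form $\int(F_0\cdot\varphi+F_1:\nabla\varphi)+\int_{\partial\Omega}F_2\cdot\varphi$ with $F_0,F_2\in L^2_Z$ and $F_1\in H_Z^{1/4}$. Smoothness follows from Lemma 5.

If $\partial_th=Bv$, then $\Phi$ is $C^1$ in $(t,x)$. Let $\psi\circ\Phi=\Pi\varphi$. If one of $\psi,\varphi$ is smooth, the other is $H^1$ in space-time. The flow of $\psi$ changes the height at the rate $B\varphi$, so $dE(\Gamma_h;\psi)=\langle E'(h),B\varphi\rangle$ for smooth $\psi$. This is clear for smooth $h$ and follows in general by approximation. By (3.1) this expression is bounded by $C\|\psi\|_1$. Hence (1.3) and the tested form of (3.2) both extend to space-time $H^1$ test fields, and the chain rule turns one into the other.

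Since $\int Bv=0$, $\int h$ is conserved. Difference quotients give $\frac d{dt}E(h)=\langle E'(h),Bv\rangle$ and
$$\tfrac12\tfrac d{dt}\langle Mv,v\rangle=-\langle\mathcal F,v\rangle-\tfrac12\langle\dot Mv,v\rangle.$$
The field $c$ is tangent to $\Sigma$ and to the wall, and $\operatorname{div}c=-\dot J$. So the volume term in $\langle\mathcal R,v\rangle$ equals $-\frac12\langle\dot Mv,v\rangle$, and (1.4) follows. ∎

### A chart for the interface

Fix $(v_0,h_0)\in\mathcal M^{\delta_0}$ and let $0<\delta\le\delta_0$. Choose $\omega>0$ so that $\ell(p,jh)+\frac\omega2h^2$ has positive definite Hessian $\mathfrak a$ in $jh$ along $h_0$. Set
$$\eta=\mathcal K(h):=E'(h)+\omega h,\qquad K=\mathcal K'(h_0),\qquad M_0=M(h_0),\qquad A=A(h_0),$$
$$X_1=V_Z^{1+\delta}\times H_Z^{-1/2+\delta}(\Sigma),\qquad X_0=V_Z^{-1+\delta}\times H_Z^{-3/2+\delta}(\Sigma).$$
We embed $X_1$ compactly in $X_0$ by $(v,\eta)\mapsto(M_0v,\eta)$.

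By Lemmas 4 and 6, $\mathcal K$ is a local diffeomorphism. By (3.1), $(v,\eta)\in X_1$ is therefore a chart of $\mathcal M^\delta$. Moreover, $\mathcal K'(h)$ extends to a smooth family of isomorphisms $H_Z^{1/2+\delta}\to H_Z^{-3/2+\delta}$ for $h$ near $h_0$. The mean value formula for $\mathcal K(h(t'))-\mathcal K(h(t))$ shows that, along continuous curves in the chart, $\partial_th=Bv$ is equivalent to
$$\partial_t\eta=\mathcal K'(h)Bv. \tag{3.3}$$

### The principal part

In the collar put $b=v_0'/J$, with $J$ evaluated at $h_0$, and
$$\mathcal D_bh=(-b\,\partial_z\bar h,\ b\cdot\nabla_\Sigma\bar h).$$
The field $b$ is continuous, has no $z$-component, and is tangent to the wall. Define
$$L_\lambda(v,\eta)=\big(\lambda M_0v+A(v+\mathcal D_bK^{-1}\eta)+B^*\eta,\ \ \lambda\eta-KBv\big),$$
where the formula defining $A$ is also used for non-solenoidal fields.

**Lemma 9.** *At the base point, the derivative of $(v,\eta)\mapsto(\mathcal F,-\mathcal K'(h)Bv)$ equals $L_0$ plus a compact operator $X_1\to X_0$.*

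*Proof.* The contributions of $\mathcal R$ and $\omega B^*h$ are compact. By Lemma 5(iii), so are the variation of $\mathcal K'(h)Bv_0$ and the variations of all coefficients in $A(h)v_0$, except that of $\Pi$ inside $\nabla(\Pi v_0)$. In collar coordinates
$$\Pi v=\big(v'/J,\ v^z+(v'/J)\cdot\nabla_\Sigma\bar h\big).$$
Differentiating at $h_0$ in the direction $h$ gives $\Pi\mathcal D_bh$. Passing to Cartesian components adds an element of $H^{1+\delta}_Z$ multiplied by $\bar h$, which is again a compact term. ∎

## 4. The resolvent estimate

Give $V^0$ the inner product $\langle M_0\cdot,\cdot\rangle$, and complexify all spaces. With $V^0$ as pivot, there is a self-adjoint $\Lambda\ge1$ whose Hilbert scale is $V^s$ for $|s|\le\frac54$. Put
$$\|v\|_{s,\lambda}=\|(|\lambda|+\Lambda^2)^{s/2}v\|.$$
For $s\ge0$ this is uniformly equivalent to $\|v\|_s+|\lambda|^{s/2}\|v\|_0$, and $\|\cdot\|_{-s,\lambda}$ is the dual norm. A further subscript $Z$ adds the norms of the $Z_i$-derivatives. On dual spaces, $Z_i$ is always defined by transposition, as in Section 2.

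**Proposition 10.** *There is $\delta_1\in(0,\delta_0]$ such that for $0<\delta\le\delta_1$:*

(i) *For $\operatorname{Re}\lambda\ge0$ and $|\lambda|$ large, $L_\lambda:X_1\to X_0$ has a uniformly bounded inverse.*

(ii) *For $\lambda\ge1$ and $s\in\{0,\delta\}$, $\ \|(\lambda M_0+A)^{-1}f\|_{1+s,\lambda,Z}\lesssim\|f\|_{-1+s,\lambda,Z}$.*

*Proof.* **Step 1: a scale of spaces.** Let $H_K^s$ be the Hilbert scale with norm $\|K^{s/2}\cdot\|_{L^2}$. Lemma 6 gives $H_K^s=H^s$ for $|s|<\frac32$, and $H_K^s\subset H^s$ for $\frac32<s\le\frac32+\delta_0$. By interpolation the inclusion also holds for $s=\frac32$. For $|s|\le\delta_0$ put
$$Y^s=V^{1+s}\times H_K^{-1/2+s},\qquad W^s=V^{-1+s}\times H_K^{-3/2+s},$$
with squared norms
$$\|v\|_{1+s,\lambda}^2+\|\eta\|^2_{H_K^{-1/2+s}}+|\lambda|^2\|\eta\|^2_{H_K^{-3/2+s}},\qquad\|f\|^2_{-1+s,\lambda}+\|\eta\|^2_{H_K^{-3/2+s}}.$$
By the spectral theorem these are exact complex interpolation scales. By Lemma 5, $L_\lambda:Y^s\to W^s$ is bounded uniformly in $\lambda$.

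**Step 2: a uniform lower bound at $s=0$.** Suppose there is a sequence, whose index we omit, with
$$\operatorname{Re}\lambda\ge0,\quad|\lambda|\to\infty,\quad\|(v,\eta)\|_{Y^0}=1,\quad L_\lambda(v,\eta)=(f,Kg)\to0\text{ in }W^0.$$
Put $h=K^{-1}\eta$. Then $\lambda h-Bv=g\to0$ in $H^{1/2}$, $\|h\|_{1/2}\lesssim|\lambda|^{-1}$, and $h\rightharpoonup0$ in $H^{3/2}$.

Given $\varepsilon\in(0,1)$, choose a smooth field $b_1$ without $z$-component, tangent to the wall, with $\|b-b_1\|_\infty\le\varepsilon$. Set
$$Ch=\big(-\partial_z(b_1\bar h),\ \operatorname{div}_\Sigma(b_1\bar h)\big)\in V^1,\qquad U=v+Ch.$$
This is a solenoidal version of Alinhac's good unknown [1]. We have $\|Ch\|_0\le C_\varepsilon|\lambda|^{-1}$. By Lemma 5(iv), $\|Ch-\mathcal D_bh\|_1=O(\varepsilon)+o(1)$, where constants in $O(\cdot)$ do not depend on $\varepsilon$. Hence $\|U\|_{1,\lambda}=O(1)+o(1)$, $\|U\|_0\to0$, and
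$$\|\lambda M_0U+AU+B^*Kh\|_{-1,\lambda}=O(\varepsilon)+o(1),\qquad BU=\lambda h+\operatorname{div}_\Sigma(b_1h)-g. \tag{4.1}$$

We claim that
$$|\operatorname{Re}\langle Kh,\operatorname{div}_\Sigma(b_1h)\rangle|\le C_\varepsilon\int_\Sigma(1+|b_1\cdot\nabla\mathfrak a|)\,|jh|^2\to0. \tag{4.2}$$
For smooth $h$ the inequality follows by integration by parts, because $\mathfrak a$ is symmetric and $b_1$ is tangent to $\partial\Sigma$. It extends by continuity to $H^{3/2+\delta_0}\supset H_K^{3/2+\delta_0}$, and then by density to $H_K^{3/2}$. On $\Sigma$ the field $b_1$ is a combination of the $Z_i$, so $b_1\cdot\nabla\mathfrak a\in H^{1/2}\subset L^4$. Also $jh\to0$ in $L^{8/3}$ by compactness. This proves (4.2).

Test (4.1) with $U$ and take real parts. The terms $\operatorname{Re}\lambda\,\langle M_0U,U\rangle$ and $\operatorname{Re}\lambda\,\langle Kh,h\rangle$ are nonnegative. By (4.2), and Korn's inequality applied in the physical variables,
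$$\limsup\|U\|_1^2=O(\varepsilon).$$

Next test (4.1) with $\varphi=RK^{1/2}h$. Lemma 7 gives $\|\varphi\|_1\lesssim1$ and $\|\varphi\|_0\lesssim\|h\|_{1/2}\lesssim|\lambda|^{-1}$. The inertial term is therefore at most $C\|U\|_0\to0$. Since $\langle Kh,B\varphi\rangle=\|h\|^2_{H_K^{3/2}}+o(1)$, we obtain
$$\limsup\|h\|^2_{H_K^{3/2}}=O(\sqrt\varepsilon).$$

As $\varepsilon$ is arbitrary, $h\to0$ in $H_K^{3/2}$, and then $v=U-Ch\to0$ in $V^1$. The second equation gives $|\lambda|\|h\|_{1/2}\to0$. Testing the first with $v$ gives $|\lambda|\|v\|_0^2\to0$. This contradicts the normalization.

The same argument gives a lower bound uniform in $t\in[0,1]$ when $b$ is replaced by $tb$: pass to a subsequence along which $t$ converges.

**Step 3: surjectivity at $s=0$.** By the method of continuity we may take $b=0$ and $\lambda$ large and real. Eliminating $v$ leaves an equation for $\eta\in H^{-1/2}$ with the quadratic form
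$$\lambda\langle K^{-1}\eta,\eta\rangle+\langle(\lambda M_0+A)^{-1}B^*\eta,B^*\eta\rangle\ge c_\lambda\big(\|\eta\|_{-1}^2+\|B^*\eta\|^2_{V^{-1}}\big).$$
By Lemma 7 the right side controls $\|\eta\|^2_{-1/2}$, so the Lax–Milgram lemma applies.

**Step 4: extrapolation.** We use Šneĭberg's theorem [18] in its quantitative form [2, Theorem A.1]: an operator bounded on a complex interpolation scale and invertible at an interior point is invertible nearby, and the interval and the inverse bound depend only on that point, the endpoint norms and the given inverse bound. Hence $L_\lambda:Y^\delta\to W^\delta$ is uniformly invertible for $0<\delta\le\delta_1$.

For $\delta>0$ we have $Y^\delta=V^{1+\delta}\times H^{-1/2+\delta}$ and $W^\delta=V^{-1+\delta}\times H^{-3/2+\delta}$, so the flows act on these spaces. By Lemmas 4–6, $L_0$ is admissible, and so is $M_0:V^0\to(V^0)^*$. For any $N:V^0\to(V^0)^*$,
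$$\|\lambda Nv\|_{-1+\delta,\lambda}\lesssim\|N\|\,\|v\|_{1+\delta,\lambda},$$
and likewise with $Z$-derivatives. Thus regular approximations of $L_0$ and $M_0$ give regular approximations of $L_\lambda$, with errors and commutators bounded uniformly in $\lambda$. Lemma 4 proves (i).

For (ii), Korn's inequality and the Lax–Milgram lemma give the estimate at $s=0$ without $Z$. Apply Šneĭberg's theorem and Lemma 4 in the same way. ∎

By (i) and the equation, $|\lambda|\|y\|_{X_0}+\|y\|_{X_1}\lesssim\|L_\lambda y\|_{X_0}$. So $-L_0$ is sectorial with domain $X_1$. This domain is dense, because $X_0$ is reflexive.

## 5. The inertia, and the proof of Theorem 1

Write $\mathcal V_1=V_Z^{1+\delta}$, $\mathcal H=V_Z^0$ and $\mathcal V_0=V_Z^{-1+\delta}$. By Lemma 4, $M_0$ is an isomorphism $\mathcal H\to(V^0)^*_Z$. We use it to identify $\mathcal V_1\subset\mathcal H\subset\mathcal V_0$. Then $M(h)=I+N(h)$, with $N(h_0)=0$ and $N$ smooth into $\mathcal L(\mathcal H)$.

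The operator $N(h)$ need not act on either $\mathcal V_0$ or $\mathcal V_1$. We therefore factor $I+N$ by block Gaussian elimination, in the spirit of [8].

**Lemma 11.** *For small $N\in\mathcal L(\mathcal H)$ there are invertible $S(N)\in\mathcal L(\mathcal V_0)$ and $T(N)\in\mathcal L(\mathcal V_1)$, analytic in $N$, with $S(0)=T(0)=I$ and*
$$S(N)(I+N)v=T(N)v\qquad(v\in\mathcal V_1).$$
*They have two further properties.*

(i) *For fixed $f\in\mathcal V_0$ and $v\in\mathcal V_1$, the maps $N\mapsto S'(0)[N]f\in\mathcal V_0$ and $N\mapsto T'(0)[N]v\in\mathcal V_1$ are compact.*

(ii) *We have $(S(N_1)-S(N))(I+N)v=\Theta(N,N_1)[N_1-N,v]$. Here $\Theta(N,N_1)$ is a bounded bilinear map on $\mathcal L(\mathcal V_1,\mathcal H)\times\mathcal V_1$, analytic in $N,N_1$, with values in a fixed space compactly embedded in $\mathcal V_0$.*

*Proof.* For $j\ge0$ let $\lambda_j=2^j$ and $Q_j=\lambda_j(\lambda_j+A)^{-1}$. Proposition 10(ii) shows that the $Q_j$ are uniformly bounded on $\mathcal H$ and on $\mathcal V_1$. Since $I-Q_j=\lambda_j^{-1}AQ_j$, it also gives
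$$\lambda_j^{-1}\|Q_jx\|_{\mathcal V_1}+\|(I-Q_j)x\|_{\mathcal V_0}\lesssim\lambda_j^{-(1-\delta)/2}\|x\|_{\mathcal H}. \tag{5.1}$$
Its case $s=0$ gives
$$\|Q_jf\|^2_{\mathcal H}\lesssim\lambda_j\|f\|^2_{-1,\lambda_j,Z},\qquad\|(I-Q_j)v\|_{\mathcal H}^2\lesssim\lambda_j^{-1}\|Av\|^2_{-1,\lambda_j,Z}.$$
As $\sum_j\lambda_j^\delta(\lambda_j+\Lambda^2)^{-1}\lesssim\Lambda^{2\delta-2}$, it follows that
$$\sum_j\lambda_j^{\delta-1}\|Q_jf\|_{\mathcal H}^2\lesssim\|f\|_{\mathcal V_0}^2,\qquad\sum_j\lambda_j^{1+\delta}\|(I-Q_j)v\|^2_{\mathcal H}\lesssim\|v\|^2_{\mathcal V_1}. \tag{5.2}$$

Choose a self-adjoint $\Lambda_*\ge1$ on $\mathcal V_0$ with domain $\mathcal V_1$. Let $P_j$ be its spectral projection for $[2^j,2^{j+1})$. It has finite rank, because $\mathcal V_1\subset\mathcal V_0$ is compact. By (5.1),
$$\|P_jx\|_{\mathcal V_0}\approx\lambda_j^{-1}\|P_jx\|_{\mathcal V_1}\lesssim\lambda_j^{-(1-\delta)/2}\|x\|_{\mathcal H}. \tag{5.3}$$
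With $G_j=(I+NQ_j)^{-1}N\in\mathcal L(\mathcal H)$, define
$$S(N)=I-\sum_jP_jG_jQ_j,\qquad T(N)=I+\sum_jP_jG_j(I-Q_j).$$
By orthogonality, (5.2) and (5.3), the sums converge strongly and have norm $O(\|N\|)$ in $\mathcal L(\mathcal V_0)$ and $\mathcal L(\mathcal V_1)$ respectively. Expanding $G_j$ in powers of $N$ proves analyticity. On $\mathcal H$ we have
$$S(N)=\sum_jP_j(I+NQ_j)^{-1},\qquad(I+NQ_j)^{-1}(I+N)=I+G_j(I-Q_j),$$
which proves the factorization.

By (5.2), the maps in (i) are norm limits of their partial sums, which have finite rank. For (ii), the resolvent identity gives
$$\Theta(N,N_1)[\dot N,v]=-\sum_jP_j(I+N_1Q_j)^{-1}\dot Nv_j,\qquad v_j=Q_jv+Q_jG_j(I-Q_j)v.$$
By (5.1) and (5.2), $\|v_j\|_{\mathcal V_1}\lesssim\|v\|_{\mathcal V_1}$. By (5.3), the series converges absolutely in the domain of $\Lambda_*^{1/4}$. ∎

We use the following standard results of Lunardi [15, §8.1 and Theorems 9.1.2, 9.1.3].

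> **(L)** Let $X_1\subset X_0$ be densely embedded Banach spaces, and let $F$ be smooth from an open subset of $X_1$ to $X_0$. Suppose $F'(y_0)$ is sectorial with domain $X_1$. Then, for some $\tau>0$, the equation $\partial_ty=F(y)$ has solutions in $C([0,\tau];X_1)\cap C^1([0,\tau];X_0)$ for all data near $y_0$, with Lipschitz dependence on the data.
>
> Suppose also that $F(y_0)=0$ and $F'(y_0)$ has compact resolvent. If all eigenvalues have negative real part, $y_0$ is exponentially stable in $X_1$. If one has positive real part, a nonconstant solution in any given neighbourhood of $y_0$ converges to $y_0$ as $t\to-\infty$.

**Proof of Theorem 1.** Put $w=T(N(h))v=S(N(h))M(h)v$. Then $y=(w,\eta)\in X_1$ is a chart of $\mathcal M^\delta$ near the base point $y_0$.

By Lemma 5, $N'(h)$ extends to a bounded map $H_Z^{1/2+\delta}(\Sigma)\to\mathcal L(\mathcal V_1,\mathcal H)$, depending smoothly on $h$. So if a continuous curve satisfies $\partial_th=Bv$, then $N(h(t))$ is continuous in $\mathcal L(\mathcal H)$ and $C^1$ in $\mathcal L(\mathcal V_1,\mathcal H)$. Take difference quotients and use Lemma 11(ii). We find that (3.2) is equivalent to
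$$\partial_ty=F(y):=\Big(-S(N)\mathcal F(v,h)+\Theta(N,N)[N'(h)Bv,v],\ \ \mathcal K'(h)Bv\Big), \tag{5.4}$$
where $h=\mathcal K^{-1}(\eta)$, $N=N(h)$ and $v=T(N)^{-1}w$.

The map $F$ is smooth from a neighbourhood of $y_0$ in $X_1$ to $X_0$. By Lemmas 9 and 11, $F'(y_0)=-L_0+C$ with $C:X_1\to X_0$ compact. Ehrling's lemma gives $\|Cy\|_{X_0}\le\varepsilon\|y\|_{X_1}+C_\varepsilon\|y\|_{X_0}$, so $F'(y_0)$ is sectorial. Now (L) gives existence and Lipschitz dependence.

Suppose two solutions agree up to time $t_0$. Take their common state at $t_0$ as base point, and take $\delta$ small. Their difference $x$ in the chart satisfies $x(t_0)=0$ and $\partial_tx=F'(y_0)x+r$, with $\|r\|_{X_0}\le\varepsilon\|x\|_{X_1}$ for a short time. In Hilbert space, Plancherel's theorem turns the resolvent estimate into
$$\|x\|_{L^2(X_1)}\le C\|r\|_{L^2(X_0)} \tag{5.5}$$
on bounded intervals. Hence $x=0$, and solutions are unique.

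Lemma 8 gives the conservation of $\int h$ and (1.4). Finally, suppose the quantity in the blow-up criterion is bounded along a sequence $t_k\to T_*<\infty$. A subsequence of the states then converges in $\mathcal M^{\delta/2}$. Local existence near the limit continues the solution beyond $T_*$, a contradiction. ∎

## 6. Stability and instability

Take the equilibrium $(0,0)$ as base point, so that $b=0$. Write $\mathcal Q=E''(0)=K-\omega$ and $\langle A_\beta v,\varphi\rangle=\langle Av,\varphi\rangle+\int_{\partial\Omega}\beta v\cdot\varphi$. By Korn's inequality, $A_\beta$ is coercive on $V^1$.

To remove the neutral direction caused by volume conservation, replace the second component of (5.4) by $\mathcal K'(h)(Bv-h_\Sigma)$. Then $\partial_th_\Sigma=-h_\Sigma$. Solutions that start with $h_\Sigma=0$, and solutions bounded as $t\to-\infty$, therefore solve the original problem. The linearization is still sectorial with compact resolvent. Its eigenvalue problem is
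$$\lambda M_0v+A_\beta v+B^*\mathcal Qh=0,\qquad\lambda h=Bv-h_\Sigma. \tag{6.1}$$

**Proof of Theorem 2(a).** If $\operatorname{Re}\lambda\ge0$ in (6.1), then $h_\Sigma=0$ and
$$\lambda\langle M_0v,v\rangle+\langle A_\beta v,v\rangle+\bar\lambda\langle\mathcal Qh,h\rangle=0.$$
So $v=0$. Testing with $Rh$ then gives $\langle\mathcal Qh,h\rangle=0$, hence $h=0$. Apply (L).

**Proof of (b).** We use the variational construction of growth rates from [9]. On $\mathcal W=\{v\in V^1:Bv\in H^1\}$ let
$$\alpha(\lambda)=\inf_{\|Bv\|_{L^2}=1}\Big(\lambda^2\langle M_0v,v\rangle+\lambda\langle A_\beta v,v\rangle+\langle\mathcal QBv,Bv\rangle\Big),\qquad\lambda>0.$$
The infimum is attained, by coercivity and compactness. The function $\alpha+\omega$ is positive and nondecreasing, and $\lambda^{-2}(\alpha+\omega)$ is nonincreasing, so $\alpha$ is continuous. It is negative for small $\lambda$ by Lemma 7, and tends to $+\infty$ because $\|Bv\|_{L^2}^2\lesssim\|v\|_0\|v\|_1$.

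Choose $\lambda>0$ with $\alpha(\lambda)=0$. A minimizer $v$, with $h=Bv/\lambda$, solves (6.1) against test fields in $\mathcal W$. Testing with $R\chi$, $\chi\in H^1$, shows that $\eta=Kh\in H^{-1/2}$. Thus $y=(v,\eta)\in Y^0$, and for large $\lambda'$
$$L_{\lambda'}y=\big((\lambda'-\lambda)M_0v-(A_\beta-A)v+\omega B^*h,\ (\lambda'-\lambda)\eta\big).$$
The right side lies in $W^\delta$, so $y\in Y^\delta$ by Section 4. The right side then lies in $X_0$, because $v\in V^0_Z$, $h\in H^{1/2+\delta}_Z$, $\eta\in H_Z^{-3/2+\delta}$ and $\beta v\in H_Z^{-1/2+\delta}(\partial\Omega)$. So $y\in X_1$ is an eigenvector with eigenvalue $\lambda>0$. Apply (L).

**Proof of (c).** Let $x=y-y_0$. For small data, Theorem 1 gives $\sup_{[0,\tau]}\|x\|_{X_1}\le C\|x(0)\|_{X_1}$. Apply (5.5) to $x-e^{tF'(y_0)}x(0)$, and use the smoothing of the semigroup. For some $t\in[\tau/2,\tau]$ we get
$$\|x(t)\|_{X_1}\le C\|x(0)\|_{X_0}+C\|x(0)\|_{X_1}^2.$$
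Restarting at that time, we obtain for data in a small ball $\mathcal B\subset X_1$
$$\|x(\tau)\|_{X_1}\le C\|x(0)\|_{X_0}+\tfrac12\|x(0)\|_{X_1}. \tag{6.2}$$

Consider a sequence of states in $\mathcal B$ with $h_\Sigma=0$ whose total energy tends to $E(0)$. Then $v\to0$ in $L^2$. By compactness and strict minimality, $h\to0$ in $C^1$. Since $M(h)v$ is bounded in $\mathcal H$ and $\eta$ is bounded in $H_Z^{-1/2+\delta}$, compactness gives $x\to0$ in $X_0$.

The energy is nonincreasing. So, given a small $\varepsilon>0$, every solution with sufficiently small data satisfies $C\|x\|_{X_0}\le\varepsilon/2$ whenever it is in $\mathcal B$. By (6.2) and induction, $\|x(k\tau)\|_{X_1}\le\varepsilon$ for all $k$. This proves stability.

**Proof of (d).** We first replace a competitor by one that satisfies Young's law. Let $h$ be $C^1$-small with $h_\Sigma=0$. Since $E'(0)$ is constant and $\langle K^{-1}1,1\rangle>0$, the inverse function theorem gives a small $\tilde h\in H_Z^{3/2+\delta}$ with
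$$\mathcal K(\tilde h)=\omega h+\text{const},\qquad\tilde h_\Sigma=0.$$
By (3.1), $(0,\tilde h)\in\mathcal M_0^\delta$. The functional $E+\frac\omega2\|\cdot-h\|_{L^2}^2$ is convex on a $C^1$-ball, and $\tilde h$ is its constrained critical point. Hence
$$E(\tilde h)+\tfrac\omega2\|\tilde h-h\|_{L^2}^2\le E(h). \tag{6.3}$$

Under the hypothesis of (d) there are thus arbitrarily small data $(0,\tilde h)$ with $E(\tilde h)<E(0)$. Suppose such a solution stays in a small closed ball for all time. By (1.4), $\int_0^\infty\|v\|_1^2\,dt<\infty$. Since $\partial_th=Bv$, a subsequence of $h(k+\cdot)$ converges in $C([0,1];C^1)$ to a time-independent $h_\infty$ in that ball, and $E(h_\infty)\le E(\tilde h)$.

Test (3.2) with $\zeta(t-k)Re_i$, where $\zeta\in C_c^\infty(0,1)$. All terms containing $v$ tend to zero, so $\langle E'(h_\infty),e_i\rangle=0$ for every nonconstant Neumann eigenfunction $e_i$. Hence $h_\infty$ is a nearby equilibrium of smaller energy, a contradiction.

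Finally, let $\Sigma$ be an isolated equilibrium and a local minimizer. If $h$ is small, $h_\Sigma=0$ and $E(h)=E(0)$, then (6.3) gives $h=\tilde h$. So $h$ is an equilibrium in $\mathcal M_0^\delta$, and $h=0$. The minimum is therefore strict, and the last assertion of Theorem 2 follows from (c) and (d). ∎

**Proof of Corollary 3.** Use the vertical collar, in which $\Gamma_h$ is the graph of $f=f_0+Wh$. Up to a constant,
$$E=\sigma\int_D\sqrt{1+|\nabla f|^2}-\sigma\cos\theta\int_{\partial D}f-\frac{[\![\rho]\!]g}2\int_Df^2.$$
The first two claims follow from Theorem 2(a) and (b).

Now let $\theta=\pi/2$, $f_0=0$ and $[\![\rho]\!]g=\sigma\kappa_*$. Since $\sqrt{1+s}<1+s/2$ for $s>0$, every small nonzero multiple of a first nonconstant Neumann eigenfunction has energy below $E(0)$. An equilibrium $h$ of mean zero satisfies $\langle E'(h),h\rangle=0$. Subtracting half of this identity gives
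$$E(h)-E(0)=\sigma\int_D\Big(\frac{1+|\nabla h|^2/2}{\sqrt{1+|\nabla h|^2}}-1\Big)\ge0.$$
Theorem 2(d) applies. ∎

## 7. One fluid

Restrict all bulk spaces and integrals to $\Omega_-$, and wall integrals to the wetted wall. Lemma 5 holds on $\Omega_-$, by reflection across its two faces. Korn's inequality holds because $\Phi(\Omega_-)$ is a Lipschitz domain. The fields $R\chi$ and $Ch$ are restricted to $\Omega_-$.

It remains to check that the spaces $V^s$, $0\le s<\frac32$, form an interpolation scale. Given $v$ on $\Omega_-$, put for small $z>0$
$$\tilde v'=-3v'(p,-z)+4v'(p,-2z),\qquad\tilde v^z=3v^z(p,-z)-2v^z(p,-2z).$$
This field is solenoidal, tangent to the wall, and matches $v$ on $\Sigma$. By the divergence theorem, $\tilde v^z(\cdot,z)$ has mean zero. Let $\chi(z)$ be a cutoff equal to one near $0$, and let $\Delta_N$ be the Neumann Laplacian of $\Sigma$. Then
$$\chi\tilde v-\big(\chi'\,\nabla_\Sigma\Delta_N^{-1}\tilde v^z,\ 0\big)$$
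is a solenoidal extension of $v$ to $\Omega$, tangent to the wall, and the extension operator is bounded on $H^s$ for $0\le s<\frac32$. So the one-fluid spaces are retracts of the two-fluid spaces, and they form an interpolation scale. The proofs in Sections 2–6 now apply unchanged. ∎
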